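\documentclass[11pt]{article}
\usepackage{hyperref}
\usepackage{mathpazo}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bp}{\mathrm{bp}}
\newcommand{\mono}{\mathrm{mono}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}{\mathrm{ip}}
\newcommand{\Cmin}{\mathsf{C}_{\min}}
\newcommand{\UC}{\mathsf{UC}_1}
\newcommand{\Rbool}{\mathrm{rank}_\mathbb{B}}
\newcommand{\Rbin}{\mathrm{rank}_{\mathrm{bin}}}
\newcommand{\Rreal}{\mathrm{rank}_\mathbb{R}}

\begin{document}

\title{{\bf Low-Rank Matrices without Large Monochromatic Rectangles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nisan and Wigderson (Combinatorica,~1995) showed that the log-rank conjecture is equivalent to the existence of a constant $c$ such that every $0,1$ matrix of real rank $r$ has a monochromatic rectangle of density $2^{-O(\log^c r)}$.
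We prove that such a constant must be at least $2$: for every sufficiently large $r$, there is a regular $0,1$ matrix of rank at most $r$ whose monochromatic rectangles all have density at most $2^{-(\log r)^{2-o(1)}}$.
The best exponent that we know to follow from earlier work is $\log_2 3 \approx 1.58$.
The known quadratic separations for the log-rank conjecture do not help here, because they use matrices of small binary rank, which always have large monochromatic rectangles.
Our matrices are those of XOR functions, so we also raise from $\log_2 3$ to $2-o(1)$ the exponent in the separation between parity kill number and the logarithm of Fourier sparsity due to O'Donnell, Sun, Tan, Wright, and Zhao (CCC,~2014).

The main step gives a regular matrix of binary rank at most $k$ in which almost all entries are zeros, and yet every rectangle of zeros has density at most $k^{-\widetilde{\Omega}(\log k)}$. This is tight up to $\log\log k$ factors in the exponent.
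As an application, we obtain counterexamples to the Alon-Saks-Seymour conjecture with biclique partition number at most $k$ in which every two vertex sets of density $k^{-\widetilde{\Omega}(\log k)}$ are joined by an edge.
\end{abstract}

\section{Introduction}

Let $M$ be a $0,1$ matrix. A {\em rectangle} in $M$ is the product of a set of rows and a set of columns, and its {\em density} is the fraction of the entries of $M$ that it contains. It is {\em monochromatic} if these entries are all equal. This paper concerns the relations between the following quantities.
\begin{itemize}
  \item The {\em real rank} $\Rreal(M)$ is the rank of $M$ over the reals.
  \item The {\em binary rank} $\Rbin(M)$ is the least number of rectangles that partition the ones of $M$. The {\em Boolean rank} $\Rbool(M)$ is the least number of rectangles whose union is the set of ones of $M$.
  \item For $b \in \{0,1\}$, $\mono_b(M)$ is the largest density of a rectangle whose entries all equal $b$. We put $\mono(M) = \max(\mono_0(M),\mono_1(M))$.
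\end{itemize}
We write $\overline{M}$ for the matrix obtained from $M$ by flipping every entry. Logarithms are in base $2$.

The log-rank conjecture of Lov\'asz and Saks~\cite{LS88} states that the deterministic communication complexity of a $0,1$ matrix of real rank $r$ is at most polylogarithmic in $r$.
A protocol of cost $t$ partitions the matrix into at most $2^t$ monochromatic rectangles. The conjecture therefore implies that for some constant $c$, every $0,1$ matrix $M$ of real rank $r \geq 2$ satisfies
\begin{equation}\label{eq:NW}
\mono(M) \geq 2^{-O(\log^c r)}.
\end{equation}
Nisan and Wigderson~\cite{NW95} proved the converse: if~\eqref{eq:NW} holds for some $c \geq 1$, then the communication complexity is $O(\log^{c+1} r)$.
The upper bounds of Lovett~\cite{Lovett16} and of Sudakov and Tomon~\cite{ST} were obtained through this reduction, the latter by showing that $\mono(M) \geq 2^{-O(\sqrt{r})}$.

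In the other direction, Nisan and Wigderson gave the first polynomial gap between communication complexity and the logarithm of the rank, and Kushilevitz improved its exponent to $\log_3 6$ (see~\cite{NW95}). G\"o\"os, Pitassi, and Watson~\cite{GPW18} raised the exponent to $2$, up to lower order factors.
The same exponent is now known for the number of rectangles needed to cover the zeros. Yannakakis~\cite{Yannakakis91}, in his study of the clique vs.\ independent set problem, proved that a matrix $M$ of binary rank $k \geq 2$ satisfies
\begin{equation}\label{eq:Yan}
\Rbool(\overline{M}) \leq k^{O(\log k)}.
\end{equation}
After the first super-linear lower bound of Huang and Sudakov~\cite{HS12} and the first super-polynomial one of G\"o\"os~\cite{Goos15}, Balodis, Ben-David, G\"o\"os, Jain, and Kothari~\cite{BBGJK21} found matrices with $\Rbool(\overline{M}) \geq k^{\widetilde{\Omega}(\log k)}$. Here and below, $\widetilde{\Omega}$ hides powers of $\log\log k$.
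Haviv and Parnas~\cite{HP} obtained this gap with {\em regular} matrices, whose rows and columns all have equally many ones, and Pabbaraju~\cite{Pab26} recently removed the $\log\log k$ factors.
These results also refute the Alon-Saks-Seymour conjecture, according to which the chromatic number of a graph $G$ is at most $\bp(G)+1$, where $\bp(G)$ is the least number of bicliques that partition the edges of $G$.

None of the quadratic separations gives a non-trivial bound on the exponent in~\eqref{eq:NW}.
They all bound the real rank by the binary rank, and a matrix $M$ of binary rank $k$ always satisfies
\begin{equation}\label{eq:barrier}
\mono(M) \geq \Omega(1/k^2).
\end{equation}
Indeed, if at least a $1/(4k)$ fraction of the entries are ones, then one of the $k$ rectangles is that large. Otherwise, a lemma of Gavinsky and Lovett~\cite{GL14} provides a rectangle of zeros of constant density.
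To the best of our knowledge, the strongest lower bound on $c$ that follows from earlier work is $\log_2 3 \approx 1.58$.
It comes from iterating a function of Ambainis~\cite{Ambainis06}, which has degree $2$ and cannot be made constant by fixing fewer than $3$ variables (see~\cite{Tal13,OSTWZ14}), and composing the result with a standard gadget.

\subsection{Our Contribution}

We show that~\eqref{eq:NW} is false for every $c<2$.
An {\em XOR matrix} is a matrix of the form $M_{x,y} = F(x+y)$ for a function $F:\F_2^n \to \{0,1\}$. Such a matrix is symmetric and regular.

\begin{theorem}\label{thm:main}
For every sufficiently large integer $r$, there exists an XOR matrix $M$ satisfying
\[ \Rreal(M) \leq r \mbox{~~~and~~~} \mono(M) \leq 2^{-(\log r)^{2-o(1)}}. \]
More precisely, $\log (1/\mono(M)) \geq (\log r)^2 / 2^{O(\sqrt{\log\log r})}$.
\end{theorem}

\noindent
The theorem does not improve the exponent $2$ for the log-rank conjecture itself, and any larger exponent in it would do so.
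It shows that this exponent is already attained by the simplest lower bound technique, which only measures the largest monochromatic rectangle.
For example, every deterministic protocol for these matrices communicates $(\log r)^{2-o(1)}$ bits even on average over a uniformly random entry.

By~\eqref{eq:barrier}, the real rank in Theorem~\ref{thm:main} cannot be replaced by the binary rank. Our second result says that it can be replaced if only rectangles of zeros are considered. The construction behind it is the main ingredient in the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:binary}
For every sufficiently large integer $k$, there exists an XOR matrix $M$ with zero diagonal, in which a $1-o(1)$ fraction of the entries are zeros, satisfying
\[ \Rbin(M) \leq k \mbox{~~~and~~~} \mono_0(M) \leq k^{-\Omega(\log k/(\log\log k)^5)}. \]
\end{theorem}

\noindent
By~\eqref{eq:Yan}, this is tight up to the $\log\log k$ factors.
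Counting entries gives $\Rbool(\overline{M}) \geq k^{\widetilde{\Omega}(\log k)}$, which recovers the separations of~\cite{BBGJK21,HP}.
Those works show that a specially chosen set of zeros is hard to cover. In Theorem~\ref{thm:binary}, no zero at all lies in a large rectangle of zeros.

We give three applications. The {\em parity kill number} of a function $F:\F_2^n \to \{0,1\}$ is the least co-dimension of an affine subspace on which $F$ is constant.
Tsang, Wong, Xie, and Zhang~\cite{TWXZ13} showed that a polylogarithmic bound on it in terms of the Fourier sparsity $s$ would imply the log-rank conjecture for XOR matrices.
O'Donnell, Sun, Tan, Wright, and Zhao~\cite{OSTWZ14} proved that it can be $\Omega((\log s)^{\log_2 3})$.

\begin{corollary}\label{cor:kill}
For every sufficiently large integer $s$, there exists a Boolean function with at most $s$ nonzero Fourier coefficients whose parity kill number is at least $(\log s)^{2-o(1)}$.
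\end{corollary}

The second application gives bipartite Ramsey graphs of small real rank.

\begin{corollary}\label{cor:ramsey}
For every sufficiently large integer $r$, there exists a square $0,1$ matrix of order at least $2^{(\log r)^{2-o(1)}}$ and of real rank at most $r$ that has no monochromatic $(2r+4) \times (2r+4)$ submatrix.
\end{corollary}

The third is a bipartite strengthening of the refutation of the Alon-Saks-Seymour conjecture. Its case $A=B$ bounds the size of independent sets, and thus gives a lower bound of $k^{\widetilde{\Omega}(\log k)}$ on the chromatic number.

\begin{corollary}\label{cor:ASS}
For every sufficiently large integer $k$, there exists a simple Cayley graph $G=(V,E)$ with $\bp(G) \leq k$, such that every two sets $A,B \subseteq V$ with no edge from $A$ to $B$ satisfy
\[ |A| \cdot |B| \leq k^{-\widetilde{\Omega}(\log k)} \cdot |V|^2. \]
\end{corollary}

\subsection{Overview of Proofs}

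As in~\cite{Goos15,BBGJK21,HP}, we construct Boolean functions and turn them into matrices by the lifting method of G\"o\"os, Lovett, Meka, Watson, and Zuckerman~\cite{GLMWZ16}.
Under this translation, degree corresponds to real rank, unambiguous DNF formulas correspond to binary rank, and certificates correspond to monochromatic rectangles.
A lower bound on covers requires one input that has no short certificate. We need functions that have no short certificate at any input.

For Theorem~\ref{thm:binary}, we construct an unambiguous DNF of width $w$ that is not a tautology, and in which some term survives every assignment to fewer than about $w^2/\log^4 w$ variables.
Our starting point is the DNF of Pabbaraju~\cite{Pab26}, in the form given by Ambainis, Iraids, and Kokainis~\cite{AIK26}.
Its input has $N$ blocks of $N$ bits. A term requires ones in half of the positions of one block, and zeros in $O(N)$ positions of the other blocks, chosen so that every two terms conflict.
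Falsifying all the terms with zeros takes $\Omega(N^2)$ of them. However, filling a single block with ones also falsifies all the terms.

To overcome this, we replace the bits by cells of $O(\log N)$ bits. The role of a one is played by a {\em valid} cell, which gives access to a table of claims about the input, all of them true. The role of a zero is played by a short proof that a cell is not valid, which we call a {\em refutation}. The claims in a table are exactly the refutations that its block needs against the other blocks.
Now a block that was filled in by an adversary causes no harm. If one of its cells is valid, then the DNF is already satisfied, and otherwise each of its cells has a short refutation.

Three further points have to be handled.
First, a table must be accessible from half of the cells of its block, wherever these cells are, and there is no room to copy it into each of them. We spread it over these cells and connect them by pointers that form a de Bruijn graph.
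Second, claims speak about tables that contain claims. We avoid circularity by defining claims as formal objects, none of whose values depends on the value of another.
Third, writing a table changes the input, and this could falsify the very claims being written. A counting argument finds a block on which none of the required claims depends.
Pointers were used for related separations in~\cite{GPW18}, and locally checkable descriptions of certificates appear in the cheat sheets of Aaronson, Ben-David, and Kothari~\cite{ABK16} and in~\cite{Pab26,AIK26,BK26}.

For Theorem~\ref{thm:main}, both values of the function must be hard to force, and we proceed by induction.
Suppose that we have a map of degree $d$ with many possible outputs, none of which can be excluded by fixing fewer than $c$ variables.
As in the cheat sheet construction, we use its output as an address. Here it selects one of many copies of the negation of the above DNF.
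Forcing the selected bit to be $0$ costs at least $c$, and forcing it to be $1$ costs almost $d^2$.
We feed $q^2$ such bits into Pabbaraju's DNF. If $c$ is sufficiently smaller than $(d/q)^2$, then an adversary with a budget of order $c q^2$ cannot force even a single one, and against zeros alone that DNF is optimal.
So the degree is multiplied by $O(q)$ and $c$ is multiplied by $\Omega(q^2)$. Repeating this step with a large $q$ gives the exponent $2-o(1)$.

\subsection{Outline}
Section~\ref{sec:prelim} contains definitions and a lemma from~\cite{Pab26,AIK26}, and Section~\ref{sec:lifting} describes the passage from functions to matrices.
Theorem~\ref{thm:binary} is proved in Section~\ref{sec:binary}, Theorem~\ref{thm:main} in Section~\ref{sec:real}, and the three corollaries in Section~\ref{sec:apps}.
The appendices supply the proofs of two lemmas that follow known arguments.

\section{Preliminaries}\label{sec:prelim}

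\subsection{Certificates and Degree}

A {\em restriction} is an assignment of values to some of the variables of a function, and its {\em size} is the number of these variables.
Let $f:\{0,1\}^n \to \{0,1\}$ be a non-constant function. A restriction is a {\em $b$-certificate} of $f$ if $f(x)=b$ for every input $x$ that extends it. We use the following measures.
\begin{itemize}
  \item $\Cmin^b(f)$ is the least size of a $b$-certificate of $f$, and $\Cmin(f) = \min(\Cmin^0(f),\Cmin^1(f))$.
  \item $\deg(f)$ is the least degree of a real polynomial that agrees with $f$ on $\{0,1\}^n$.
  \item $\UC(f)$ is the least width of an unambiguous DNF for $f$. The {\em width} of a DNF is the largest number of literals in a term, and a DNF is {\em unambiguous} if no input satisfies two of its terms.
\end{itemize}
An unambiguous DNF equals the sum of its terms, so $\deg(f) \leq \UC(f)$.

\subsection{Hitting Sequences}

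The next lemma is, up to constants, from~\cite{AIK26}, where it simplifies a step of~\cite{Pab26}. A proof is included in Appendix~\ref{app:seq}.

\begin{lemma}[\cite{Pab26,AIK26}]\label{lemma:seq}
For every integer $N \geq 1$, there exist maps $P_1,\ldots,P_N : [5N] \to [N]$ such that for every set $S \subseteq [N]$ with $|S| \geq N/2$, the numbers
\[ \tau_j(S) = \min\{ t \mid P_j(t) \in S\} \]
are defined for all $j \in [N]$ and satisfy $\sum_{j \in [N]} \tau_j(S) \leq 5N$.
\end{lemma}

\section{Lifting from Certificates to Rectangles}\label{sec:lifting}

Let $f:\{0,1\}^n \to \{0,1\}$ be a non-constant function, and put
\begin{equation}\label{eq:ell}
\ell = 4 \cdot \lceil \log (2n) \rceil.
\end{equation}
Define $\ip:\F_2^\ell \to \{0,1\}$ by $\ip(z) = z_1z_2+z_3z_4+\cdots+z_{\ell-1}z_\ell \pmod 2$.
We associate with $f$ the XOR matrix $M_f$ whose entry at $x,y \in (\F_2^\ell)^n$ is
\[ f\big(\ip(x_1+y_1),\ldots,\ip(x_n+y_n)\big). \]
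We first bound its ranks.

\begin{lemma}\label{lemma:ranks}
It holds that $\Rreal(M_f) \leq 2^{2\ell \cdot \deg(f)}$ and $\Rbin(M_f) \leq 2^{2\ell \cdot \UC(f)}$.
\end{lemma}

\begin{proof}
Put $d = \deg(f)$. The multilinear polynomial of $f$ has at most $(n+1)^d \leq 2^{\ell d}$ monomials. Each of them contributes a matrix with at most $2^{\ell d}$ distinct rows, and the first bound follows.

Next, take an unambiguous DNF for $f$ of width $w = \UC(f)$, with no unsatisfiable terms. Its terms define disjoint subcubes of measure at least $2^{-w}$, so there are at most $2^w$ of them.
Consider a term on a set $I$ of variables. The entries $(x,y)$ that satisfy it split into at most $2^{\ell w}$ rectangles according to the value of $(x_i)_{i \in I}$.
This partitions the ones of $M_f$ into at most $2^{w+\ell w} \leq 2^{2\ell w}$ rectangles.
\end{proof}

The lifting theorems of~\cite{GLMWZ16,Goos15,HP} are stated for entire covers or decompositions of a matrix. We need the following version for a single rectangle. It is proved by the same method in Appendix~\ref{app:lift}.

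\begin{lemma}\label{lemma:lift}
For each $b \in \{0,1\}$, it holds that $\mono_b(M_f) \leq 2^{-\ell \cdot \Cmin^b(f)/2}$.
In addition, the fraction of ones in $M_f$ is at most $2 \cdot |f^{-1}(1)|/2^n$.
\end{lemma}

\section{Binary Rank and Rectangles of Zeros}\label{sec:binary}

In this section we prove the following theorem and derive Theorem~\ref{thm:binary} from it.

\begin{theorem}\label{thm:dnf}
For every sufficiently large integer $w$, there exists a non-constant Boolean function $g$ on at most $w^2$ variables, which equals $1$ on an $o(1)$ fraction of its inputs, such that
\[ \UC(g) \leq w \mbox{~~~and~~~} \Cmin^0(g) \geq \Omega(w^2/\log^4 w). \]
\end{theorem}

\subsection{The Construction}

For an integer $m \geq 2$, put
\[ K = 2^m, \qquad N = 2K-1, \qquad Q = 136 \cdot N^3, \]
and let $P_1,\ldots,P_N$ be the maps given by Lemma~\ref{lemma:seq}.

\paragraph{Cells.}
The input consists of $N$ {\em blocks} with $N$ {\em cells} in each. The $v$th cell of block $i$ is denoted by $(i,v)$. Every cell stores
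\begin{itemize}
  \item a {\em $0$-pointer} and a {\em $1$-pointer}, which are elements of $[N]$, and
  \item ten {\em records}, each consisting of an {\em offset} in $\Z_{10K}$, a {\em length} in $[5N]$, and three {\em codes} in $[Q]^2$.
\end{itemize}
A field with $R$ possible values occupies $\lceil \log R \rceil$ bits, read as an integer modulo $R$. Thus a cell has $O(m)$ bits, and every bit string is a legal input.

\paragraph{Tables.}
Fix an input and a cell $c=(i,v)$. For $p \in \{0,1\}^m$, set $v_0=v$, and for $h=1,\ldots,m$ let $v_h$ be the $p_h$-pointer of the cell $(i,v_{h-1})$. Define $\loc_c(p) = v_m$.

Fix a bijection between $\Z_{10K}$ and $\{0,1\}^m \times [10]$. The {\em table} of $c$ is a list of records indexed by $\Z_{10K}$: if $s$ corresponds to $(p,h)$, then record $s$ of the table is the $h$th record of the cell $(i,\loc_c(p))$.
We denote its offset by $o_c(s)$ and its length by $t_c(s)$. Integers used as indices of records are taken modulo $10K$.

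\paragraph{Tests, claims, and refutations.}
We first define these as formal symbols, with no reference to an input. With every cell $c=(i,v)$ we associate the {\em checks}
\[ \mathsf{Dist}(c,p,p'), \qquad \mathsf{Shift}(c,p,b), \qquad \mathsf{Twin}(c,j,p), \qquad \mathsf{Ref}(c,j,t), \]
where $p,p' \in \{0,1\}^m$ are distinct, $b \in \{0,1\}$, $j \in [N] \setminus \{i\}$, and $t \in [5N]$. We also associate with $c$ the {\em readings}
\[ \mathsf{Read}(c,s,u,e,a), \]
where $s \in \Z_{10K}$, $u \in [3]$, $e \in [2]$, and $a \in [Q]$.
The checks and the readings of $c$ are its {\em tests}. A {\em claim} is a test or the negation of a test. A claim obtained from a test of a cell in block $i$ is said to {\em concern} block $i$.

A cell has at most $K^2+2K+NK+5N^2 \leq 8N^2$ checks and at most $60NQ$ readings, hence at most $68NQ$ tests. The total number of claims is therefore at most $2 \cdot N^2 \cdot 68NQ = Q^2$.
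Fix a surjection from $[Q]^2$ onto the set of claims. In this way every code names a claim, and every record contains three claims.

A {\em refutation} of a cell $c$ is a triple of claims of one of the following two forms.
\begin{enumerate}
  \item $(\neg T, \neg T, \neg T)$, where $T$ is a check of $c$.
  \item $\big(\mathsf{Read}(c,s,u,1,a_1),~\mathsf{Read}(c,s,u,2,a_2),~\neg \gamma \big)$, where $\gamma$ is the claim named by $(a_1,a_2)$. Double negations are cancelled.
\end{enumerate}

\paragraph{Values of the tests.}
On a given input, the tests of a cell $c=(i,v)$ are evaluated as follows.
\begin{itemize}
  \item $\mathsf{Dist}(c,p,p')$ is true if $\loc_c(p) \neq \loc_c(p')$.
  \item $\mathsf{Shift}(c,p,b)$ is true if the $b$-pointer of the cell $(i,\loc_c(p))$ equals $\loc_c(p_2 \cdots p_m b)$.
  \item $\mathsf{Twin}(c,j,p)$ is true if the cell $c' = (i,P_j(t_c(j)))$ satisfies $\loc_{c'}(p) = \loc_c(p)$.
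  \item $\mathsf{Ref}(c,j,t)$ is true if either $t > t_c(j)$, or the three claims in record $o_c(j)+t$ of the table of $c$ form a refutation of the cell $(j,P_i(t))$.
  \item $\mathsf{Read}(c,s,u,e,a)$ is true if the $e$th coordinate of the $u$th code in record $s$ of the table of $c$ equals $a$.
\end{itemize}
Note that $\mathsf{Ref}$ examines only the form of three claims and does not evaluate them, so the definition is not circular.

\paragraph{The function.}
A cell is {\em well-formed} if all of its checks are true. It is {\em valid} if it is well-formed and all the $30K$ claims in its table are true.
Define $g(x)=1$ if and only if some cell is valid on the input $x$.

\subsection{An Unambiguous Formula}

Two cells $c,c'$ of the same block are called {\em twins} if $\loc_c = \loc_{c'}$. The next lemma collects the basic properties of the construction.

\begin{lemma}\label{lemma:basic}
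The following statements hold on every input.
\begin{enumerate}
  \item\label{itm:local} A claim that concerns block $i$ is computed by a decision tree of depth $O(m^2)$ that queries only bits of block $i$.
  \item\label{itm:twins} Twins have the same table, and a twin of a valid cell is valid.
  \item\label{itm:major} A well-formed cell has at least $K$ twins, counting itself. Every two well-formed cells of the same block are twins.
  \item\label{itm:sound} If the three claims of a refutation of $c$ are true, then $c$ is not valid.
\end{enumerate}
\end{lemma}

\begin{proof}
To evaluate a test, it suffices to compute at most three values of the maps $\loc$ in its block and to read a constant number of cells there. Computing one such value takes $m$ pointers of $m+1$ bits each. This gives Item~\ref{itm:local}.
The table of $c$ and the values of its checks depend on $c$ only through its block and the map $\loc_c$, and this gives Item~\ref{itm:twins}.

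For Item~\ref{itm:major}, let $c$ be a well-formed cell of block $i$. By the checks $\mathsf{Dist}$, the $K$ cells $(i,\loc_c(p))$ are distinct. By the checks $\mathsf{Shift}$, the walk that starts at $\loc_c(p)$ and follows the bits of $p'$ visits
\[ \loc_c(p_2 \cdots p_m p'_1),~~\loc_c(p_3 \cdots p_m p'_1p'_2),~~\ldots,~~\loc_c(p'). \]
So each of these $K$ cells is a twin of $c$. Since $2K>N$, two well-formed cells of a block have a common twin, and thus are twins.

For Item~\ref{itm:sound}, a true refutation of the first form shows that $c$ is not well-formed. A true refutation of the second form shows that the table of $c$ contains the claim $\gamma$ and that $\gamma$ is false.
\end{proof}

\begin{lemma}\label{lemma:UC}
It holds that $\UC(g) \leq O(N m^2)$.
\end{lemma}

\begin{proof}
Let $g_i$ indicate that block $i$ has a valid cell. We first show that no input satisfies $g_i=g_j=1$ with $i \neq j$.
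Suppose that $c$ and $c'$ are valid cells of the blocks $i$ and $j$ respectively. By symmetry, we may assume that $t = t_{c'}(i)$ satisfies $t \leq t_c(j)$.
The checks $\mathsf{Twin}(c',i,p)$ show that the cell $c'' = (j,P_i(t))$ is a twin of $c'$, so $c''$ is valid.
On the other hand, the check $\mathsf{Ref}(c,j,t)$ shows that the table of $c$ contains a refutation of $c''$. Its claims are true because $c$ is valid. This contradicts Item~\ref{itm:sound} of Lemma~\ref{lemma:basic}.

Next, we describe a decision tree for $g_i$. It reads all the $O(Nm)$ bits of block $i$, which determine the well-formed cells of this block. If there are none, it rejects.
Otherwise, by Lemma~\ref{lemma:basic}, these cells share one table. The tree evaluates the $30K$ claims of this table, with $O(m^2)$ queries for each, and accepts if all of them are true. Its depth is $O(Nm^2)$.

The accepting paths of the trees for $g_1,\ldots,g_N$ are the terms of a DNF for $g$. An input follows one path in each tree and is accepted by at most one tree, so this DNF is unambiguous.
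\end{proof}

\subsection{No Short Certificates}

\begin{lemma}\label{lemma:extend}
Every restriction of size smaller than $NK/2$ extends to an input on which $g$ equals $1$.
\end{lemma}

\begin{proof}
Let $\rho$ be such a restriction. Call a cell {\em damaged} if $\rho$ fixes at least one of its bits, and call a block {\em heavy} if it has at least $K$ damaged cells. Fewer than $N/2$ blocks are heavy.

Extend $\rho$ to an input $x$ in which both pointers of every undamaged cell $(j,v)$ equal $v$. If $g(x)=1$ we are done, so assume that no cell is valid on $x$.
On this input, the map $\loc$ of an undamaged cell is constant, whereas a well-formed cell has at least $K$ twins, whose maps $\loc$ are injective. Hence, only heavy blocks contain well-formed cells.

\paragraph{Choosing a block.}
Consider a block $j$ that contains well-formed cells. They share one table, and since they are not valid, this table contains a claim $\gamma_j$ that is false on $x$. Let $\varphi(j)$ be the block that $\gamma_j$ concerns.
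There are fewer than $N/2$ heavy blocks and fewer than $N/2$ blocks of the form $\varphi(j)$. We can therefore choose a block $i$ that is neither heavy nor of this form.

We claim that every cell $c'$ outside block $i$ has a refutation $R(c')$ whose claims are true on $x$ and do not concern block $i$.
Let $j$ be the block of $c'$. If $c'$ is not well-formed, take a refutation of the first form with a check that is false on $x$. Its claims concern block $j$.
If $c'$ is well-formed, then $\gamma_j$ appears in its table, and we take the refutation of the second form that corresponds to this appearance. Its claims concern the blocks $j$ and $\varphi(j)$, both of which differ from $i$.

\paragraph{Writing a table.}
Since block $i$ is not heavy, it has at least $N-(K-1)=K$ undamaged cells. Let $S \subseteq [N]$ be a set of indices of $K$ of them, and let $\lambda:\{0,1\}^m \to S$ be a bijection.
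We obtain an input $x'$ from $x$ by rewriting only these $K$ cells. Thus $x'$ extends $\rho$, and by Item~\ref{itm:local} of Lemma~\ref{lemma:basic}, the claims of all the refutations $R(c')$ remain true on $x'$, whatever we write.

For all $p$ and $b$, set the $b$-pointer of the cell $(i,\lambda(p))$ to $\lambda(p_2 \cdots p_m b)$. Now every cell $(i,v)$ with $v \in S$ has $\lambda$ as its map $\loc$. Let $c$ be one of these cells. Its table consists of the $10K$ records of the rewritten cells, so we may fill it as we wish.

Since $|S| \geq N/2$, Lemma~\ref{lemma:seq} applies to $S$. For every $j \in [N]$, set
\[ t_c(j) = \tau_j(S) \mbox{~~~and~~~} o_c(j) = \sum_{j'<j} \tau_{j'}(S). \]
The numbers $o_c(j)+t$, for $j \in [N]$ and $t \in [\tau_j(S)]$, are distinct elements of $[5N]$. As $5N<10K$, they index distinct records.
For every $j \neq i$ and $t \in [\tau_j(S)]$, choose the codes of record $o_c(j)+t$ so that they name the claims of $R((j,P_i(t)))$.
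Fill all the remaining codes of the table with copies of a code already used, and fill the remaining offsets and lengths arbitrarily.

We verify that $c$ is valid on $x'$. The checks $\mathsf{Dist}$ and $\mathsf{Shift}$ hold by the choice of the pointers. The checks $\mathsf{Twin}$ hold because $P_j(\tau_j(S)) \in S$, and the checks $\mathsf{Ref}$ hold by the choice of the codes.
Finally, every claim in the table belongs to one of the refutations $R(c')$, so it is true. It follows that $g(x')=1$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:dnf} and~\ref{thm:binary}}

\begin{proof}[Proof of Theorem~\ref{thm:dnf}]
By Lemma~\ref{lemma:UC}, we have $\UC(g) \leq C N m^2$ for an absolute constant $C$. Given $w$, take the largest $m$ with $CNm^2 \leq w$. Then $N = \Theta(w/\log^2 w)$, and the number of variables is $O(N^2m)$, which is at most $w^2$ for a large $w$.

If $g(x)=1$, then for some block $i$ and some injection $\lambda:\{0,1\}^m \to [N]$, the $b$-pointer of $(i,\lambda(p))$ equals $\lambda(p_2\cdots p_m b)$ for all $p$ and $b$.
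In a uniformly random input, the pointers are independent, and each takes any given value with probability at most $2/2^{m+1} = 1/K$. Therefore,
\[ \Pr[g(x)=1] \leq N \cdot N^K \cdot K^{-2K} \leq N \cdot (2/K)^K = o(1). \]
In particular, $g$ attains the value $0$. By Lemma~\ref{lemma:extend}, it also attains the value $1$, and it satisfies $\Cmin^0(g) \geq NK/2 \geq \Omega(w^2/\log^4 w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Put $w = \lfloor \log k/(20 \log\log k) \rfloor$, and let $g$ be given by Theorem~\ref{thm:dnf}. After negating some variables, we may assume that $g$ vanishes on the all-zero input, so that $M_g$ has zero diagonal.
The number $n$ of variables satisfies $w \leq \Cmin^0(g) \leq n \leq w^2$. Hence, the parameter $\ell$ of~\eqref{eq:ell} lies between $4\log w$ and $10 \log w$.
Lemma~\ref{lemma:ranks} gives $\Rbin(M_g) \leq 2^{20 w \log w} \leq k$. By Lemma~\ref{lemma:lift}, the fraction of ones in $M_g$ is $o(1)$, and
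\[ \log (1/\mono_0(M_g)) \geq \Omega(w^2/\log^3 w) \geq \Omega(\log^2 k/(\log\log k)^5). \qedhere \]
\end{proof}

\section{Real Rank and Monochromatic Rectangles}\label{sec:real}

The function of Theorem~\ref{thm:dnf} has short $1$-certificates, namely its terms. We now use it to construct a function of low degree that has no short certificate for either value.

\begin{theorem}\label{thm:degree}
For every sufficiently large integer $d$, there exists a non-constant Boolean function $f$ on at most $d^6$ variables satisfying
\[ \deg(f) \leq d \mbox{~~~and~~~} \Cmin(f) \geq d^2/2^{O(\sqrt{\log d})}. \]
\end{theorem}

\subsection{Low-Degree Dispersers}

The induction is carried out with maps that have many outputs.

\begin{definition}
Let $\Lambda$ be a finite set. A map $F:\{0,1\}^n \to \Lambda$ is a {\em $(d,c)$-disperser} if for every $a \in \Lambda$,
\begin{enumerate}
  \item the indicator function $[F=a]$ has degree at most $d$, and
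  \item every restriction of size smaller than $c$ extends to an input $x$ with $F(x)=a$.
\end{enumerate}
\end{definition}

The following lemma enlarges a disperser by an arbitrary factor, and decreases the ratio $c/d^2$ by only a constant factor.

\begin{lemma}\label{lemma:step}
Let $q \geq 2$ be an integer, and let $F:\{0,1\}^n \to \Lambda$ be a $(d,c)$-disperser with $|\Lambda| \geq c$.
Let $g$ be a non-constant Boolean function on $n'$ variables with $\deg(g) \leq d$ and $\Cmin^0(g) \geq cq^2/2$.
Then, there exists a $(13qd,\,cq^2/2)$-disperser with range $\Lambda$ on $q^2 \cdot (2n+|\Lambda| n')$ variables.
\end{lemma}

\begin{proof}
The variables are divided into $q^2$ {\em units}, indexed by the pairs $(i,v) \in [q]^2$.
A unit consists of two copies $F',F''$ of $F$ and a copy $g_a$ of $g$ for each $a \in \Lambda$, all on disjoint sets of variables.
The {\em label} of the unit is the value of $F''$, and its {\em bit} is
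\[ \sum_{a \in \Lambda} [F'=a] \cdot (1-g_a). \]
Denote the label and the bit of unit $(i,v)$ by $L_{i,v}$ and $z_{i,v}$. Each $z_{i,v}$ is a Boolean function of degree at most $2d$.

We combine the bits by the DNF of~\cite{Pab26,AIK26}. Apply Lemma~\ref{lemma:seq} with $q$ in place of $N$. For $i \in [q]$ and $S \subseteq [q]$ with $|S| \geq q/2$, let $T_{i,S}$ be the indicator of the event that
\[ \{ v \mid z_{i,v}=1\} = S \mbox{~~~and~~~} z_{j,P_i(t)}=0 \mbox{~~for all $j \neq i$ and $t \in [\tau_j(S)]$.} \]
This event prescribes at most $q+5q$ bits, so the degree of $T_{i,S}$ is at most $12qd$.
The events are pairwise disjoint. This is clear for two events with the same $i$. For $T_{i,S}$ and $T_{j,S'}$ with $i \neq j$, we may assume by symmetry that $t=\tau_i(S')$ satisfies $t \leq \tau_j(S)$. Then the first event requires $z_{j,P_i(t)}=0$, and the second requires $z_{j,P_i(t)}=1$ because $P_i(t) \in S'$.

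Fix some $a_0 \in \Lambda$. Define $\widetilde{F} = L_{i,\min S}$ if $T_{i,S}=1$, and $\widetilde{F}=a_0$ if none of the events occurs. For $a \neq a_0$, we have
\[ [\widetilde{F}=a] = \sum_{i,S} T_{i,S} \cdot [L_{i,\min S}=a], \]
and this has degree at most $12qd+d \leq 13qd$. The same bound holds for $a_0$, since the indicators sum to $1$.

It remains to verify the second condition of the definition. Let $\rho$ be a restriction of size smaller than $cq^2/2$. Call a unit {\em damaged} if $\rho$ fixes at least $c$ of its variables. We make two observations.
\begin{itemize}
  \item In every unit, $\rho$ can be extended so that the bit is $0$. Indeed, the size of $\rho$ is smaller than $\Cmin^0(g)$, so all the copies $g_a$ can be made equal to $1$.
  \item In every undamaged unit, $\rho$ can be extended so that the bit is $1$ and the label takes any prescribed value. Indeed, by $|\Lambda| \geq c$, some copy $g_a$ has no fixed variable, and it can be made equal to $0$. Since $F$ is a $(d,c)$-disperser, we can make $F'$ equal to this $a$ and $F''$ equal to the prescribed value.
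\end{itemize}
Fewer than $q^2/2$ units are damaged. Hence, for some $i \in [q]$, the set $S$ of all $v$ for which $(i,v)$ is undamaged satisfies $|S| \geq q/2$.
Given $a \in \Lambda$, extend $\rho$ so that the units $(i,v)$ with $v \in S$ have bit $1$ and label $a$, and all the other units have bit $0$. Then $T_{i,S}=1$ and $\widetilde{F}=a$, as required.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:degree} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Put $q = 2^{\lceil \sqrt{\log d}\, \rceil}$ and $\Lambda = \{0,1\}^{\lceil 2\log d \rceil}$, so that $d^2 \leq |\Lambda| \leq 2d^2$. For $h \geq 0$, define
\[ d_h = q^2 \cdot (13q)^h, \qquad c_h = (q^2/2)^h, \qquad n_h = (4q^2)^h \cdot d^4. \]
We prove by induction that whenever $d_h \leq d$, there is a $(d_h,c_h)$-disperser with range $\Lambda$ on at most $n_h$ variables.
For $h=0$, take the identity map on $\Lambda$. It is onto, and its indicators have degree $\lceil 2\log d \rceil \leq q^2$.

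Suppose that such a disperser exists for some $h$ with $d_h \leq d$. Apply Theorem~\ref{thm:dnf} with $w=d_h$, which is large since $d_h \geq q^2$. It gives a non-constant function $g$ on at most $d^2$ variables with $\deg(g) \leq d_h$ and
\[ \Cmin^0(g) \geq \Omega(d_h^2/\log^4 d) \geq d_h^2/q^2 \geq q^{2h+2} \geq c_h q^2/2. \]
The second inequality holds for a large $d$, because $q$ grows faster than every power of $\log d$.
We also have $c_h \leq d_h^2 \leq |\Lambda|$. So Lemma~\ref{lemma:step} gives a $(d_{h+1},c_{h+1})$-disperser on at most $q^2 \cdot (2n_h+2d^4) \leq n_{h+1}$ variables, completing the induction.

Let $h$ be the largest integer with $d_h \leq d$, and let $f$ be the first output bit of the corresponding disperser.
The function $f$ is a sum of indicators of outputs, so $\deg(f) \leq d$. Every restriction of size smaller than $c_h$ leaves both values possible, so $f$ is non-constant and $\Cmin(f) \geq c_h$. The number of variables is at most $n_h \leq d_h^2 \cdot d^4 \leq d^6$.
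Finally, $q^h \leq d$ implies that $h \leq \sqrt{\log d}$, and the maximality of $h$ implies that $d_h > d/(13q)$. Therefore,
\[ c_h = \frac{d_h^2}{q^4 \cdot 338^h} \geq \frac{d^2}{169 \cdot q^6 \cdot 338^h} \geq \frac{d^2}{2^{O(\sqrt{\log d})}}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d = \lfloor \log r/(50\log\log r) \rfloor$, and let $f$ be given by Theorem~\ref{thm:degree}.
Since $f$ has at most $d^6$ variables, the parameter $\ell$ of~\eqref{eq:ell} satisfies $4 \leq \ell \leq 25 \log d$.
By Lemma~\ref{lemma:ranks}, the XOR matrix $M_f$ has real rank at most $2^{50 d \log d} \leq r$. By Lemma~\ref{lemma:lift},
\[ \log(1/\mono(M_f)) \geq \Cmin(f) \geq \frac{d^2}{2^{O(\sqrt{\log d})}} \geq \frac{(\log r)^2}{2^{O(\sqrt{\log\log r})}}. \qedhere \]
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Parity Kill Number}

\begin{proof}[Proof of Corollary~\ref{cor:kill}]
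Let $M_{x,y}=F(x+y)$ be the matrix of Theorem~\ref{thm:main} for $r=s$. The characters form a basis of eigenvectors of $M$, with eigenvalues proportional to the Fourier coefficients of $F$. So $F$ has at most $s$ nonzero Fourier coefficients.
If $F$ is constant on a coset $a+W$ of a subspace $W$ of co-dimension $t$, then $W \times (a+W)$ is a monochromatic rectangle of density $2^{-2t}$. Hence, $2t \geq \log(1/\mono(M)) \geq (\log s)^{2-o(1)}$.
\end{proof}

\subsection{Ramsey Matrices of Small Rank}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
Let $M$ be the matrix of Theorem~\ref{thm:main}, and put $n = \lfloor \mono(M)^{-1/4} \rfloor$.
Choose rows $x_1,\ldots,x_n$ and columns $y_1,\ldots,y_n$ of $M$ uniformly and independently. The $n \times n$ matrix $M' = (M_{x_i,y_j})$ has rank at most $r$.

Consider a value $b \in \{0,1\}$ and a non-empty set $I \subseteq [n]$ with $|I| \leq r+1$.
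Let $A$ be the set of rows of $M$ that are affine combinations, as real vectors, of the rows $x_i$ with $i \in I$. Let $B$ be the set of columns $y$ with $M_{x_i,y}=b$ for all $i \in I$.
The rectangle $A \times B$ is monochromatic, so either $A$ contains at most an $n^{-2}$ fraction of the rows or $B$ contains at most an $n^{-2}$ fraction of the columns.
Call the pair $(I,b)$ {\em bad} if at least $r+3$ indices $i \notin I$ satisfy $x_i \in A$ and at least $r+3$ indices $j$ satisfy $y_j \in B$.
The sets $A$ and $B$ are determined by $(x_i)_{i \in I}$, so the pair is bad with probability at most $n^{r+3} \cdot n^{-2(r+3)}$. There are at most $2n^{r+1}$ pairs, hence for some outcome none of them is bad.

For this outcome, suppose that $M'$ has a $(2r+4) \times (2r+4)$ submatrix whose entries all equal $b$. The corresponding rows of $M$ lie in a space of dimension at most $r$, so they are affine combinations of at most $r+1$ of them. If $I$ is the set of indices of the latter, then $(I,b)$ is bad, a contradiction.
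\end{proof}

\subsection{The Alon-Saks-Seymour Conjecture}

The passage from rectangles to bicliques below is a special case of an argument of Bousquet, Lagoutte, and Thomass\'e~\cite{BLT14}.

\begin{proof}[Proof of Corollary~\ref{cor:ASS}]
Let $M$ be the matrix of Theorem~\ref{thm:binary} with $\lfloor \sqrt{k} \rfloor$ in place of $k$. As an XOR matrix with zero diagonal, it is the adjacency matrix of a simple Cayley graph $G$.
If there is no edge from $A$ to $B$, then $A \times B$ is a rectangle of zeros, and the required bound on $|A| \cdot |B|$ follows.

Partition the ones of $M$ into at most $\sqrt{k}$ rectangles $A_s \times B_s$. Since the diagonal is zero, $A_s$ and $B_s$ are disjoint.
For every edge $\{x,y\}$, there are unique indices $s,t$ with $(x,y) \in A_s \times B_s$ and $(y,x) \in A_t \times B_t$, and by this disjointness they are distinct.
It follows that the bicliques $(A_s \cap B_t,\, B_s \cap A_t)$ with $s<t$ partition the edges of $G$, so $\bp(G) \leq k$.
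\end{proof}

\section*{Appendix}
\appendix

\section{Proof of Lemma~\ref{lemma:lift}}\label{app:lift}

Let $H$ be the $2^\ell \times 2^\ell$ matrix with $H_{x,y} = (-1)^{\ip(x+y)}$. For $x \neq x'$, the map $y \mapsto \ip(x+y)+\ip(x'+y)$ is a non-constant affine function over $\F_2$. The rows of $H$ are therefore orthogonal, and its spectral norm is $2^{\ell/2}$.
For a vector $x$ and a set $J$ of indices, we write $x_J = (x_j)_{j \in J}$.

\begin{claim}\label{claim:support}
Let $U \subseteq [n]$, and let $X,Y$ be independent random variables over $(\F_2^\ell)^U$. Suppose that for every $J \subseteq U$, each value of $(X_J,Y_J)$ has probability at most $2^{-3\ell|J|/2}$.
Put $Z_j = \ip(X_j+Y_j)$ for $j \in U$. Then, every $z \in \{0,1\}^U$ satisfies
\[ 0 < \Pr[Z=z] < 2 \cdot 2^{-|U|}. \]
\end{claim}

\begin{proof}
For a non-empty set $J \subseteq U$, let $\mu$ and $\nu$ be the probability vectors of $X_J$ and $Y_J$. By independence,
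\[ \|\mu\|_2^2 \cdot \|\nu\|_2^2 \leq \|\mu\|_\infty \cdot \|\nu\|_\infty \leq 2^{-3\ell|J|/2}. \]
Using~\eqref{eq:ell}, we get
\[ \Big| \mathbb{E}\big[(-1)^{\sum_{j \in J}Z_j}\big] \Big| = \big| \mu^{T} H^{\otimes |J|} \nu \big| \leq 2^{\ell|J|/2} \cdot 2^{-3\ell|J|/4} \leq (2n)^{-|J|}. \]
Fourier inversion now gives
\[ \big| 2^{|U|} \cdot \Pr[Z=z]-1 \big| \leq \sum_{\emptyset \neq J \subseteq U} (2n)^{-|J|} \leq \Big(1+\frac{1}{2n}\Big)^n-1 \leq \sqrt{e}-1 < 1. \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:lift}]
The bound on the fraction of ones follows from Claim~\ref{claim:support}, applied with $U=[n]$ and with uniform $X,Y$.

Let $A \times B$ be a rectangle of density $2^{-t}$ whose entries in $M_f$ all equal $b$, and let $(X,Y)$ be uniformly distributed over it.
Let $I \subseteq [n]$ be an inclusion-maximal set for which some value $\alpha$ satisfies
\[ \Pr[(X_I,Y_I)=\alpha] \geq 2^{-3\ell|I|/2}. \]
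Such a set exists, because the empty set has this property. The probability on the left is at most $2^t \cdot 2^{-2\ell|I|}$, hence $|I| \leq 2t/\ell$.

Condition on the event $(X_I,Y_I)=\alpha$. The variables $X$ and $Y$ remain independent, and by the maximality of $I$, their projections to $U=[n] \setminus I$ satisfy the assumption of Claim~\ref{claim:support}.
So the bits $\ip(X_j+Y_j)$ with $j \in I$ are fixed, whereas those with $j \in U$ attain every pattern with positive probability. The value of $f$ on all the resulting vectors is $b$.
The fixed bits thus form a $b$-certificate of $f$, and it follows that $\Cmin^b(f) \leq 2t/\ell$.
\end{proof}

\section{Proof of Lemma~\ref{lemma:seq}}\label{app:seq}

\begin{proof}[Proof of Lemma~\ref{lemma:seq}]
Choose $P_j(t) \in [N]$ uniformly and independently for all $j \in [N]$ and all integers $t \geq 1$.
For a fixed set $S$ with $|S| \geq N/2$, the variables $\tau_j(S)$ are independent and geometric with success probability at least $1/2$. Hence,
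\[ \mathbb{E}\big[(4/3)^{\tau_j(S)}\big] \leq \sum_{t \geq 1} 2^{-t} \cdot (4/3)^t = 2. \]
By Markov's inequality, the probability that $\sum_j \tau_j(S) > 5N$ is at most $2^N \cdot (3/4)^{5N}$.
There are at most $2^N$ sets $S$, and $4 \cdot (3/4)^5 < 1$, so for some outcome all these sums are at most $5N$. For this outcome every $\tau_j(S)$ is at most $5N$, and we may truncate the sequences to this length.
\end{proof}

\end{document}
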